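# The bound $G(k)\le 5k$ in Waring's problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, for all sufficiently large $k$, every sufficiently large integer is a sum of $5k$ positive $k$th powers. The best previous coefficient was $6.2162\ldots$. The proof rests on new moment estimates for smooth Weyl sums with arbitrary bounded coefficients.

## 1. Introduction

Let $G(k)$ be the least $s$ such that every large integer is a sum of at most $s$ positive $k$th powers. It has been conjectured since Hardy and Littlewood that $G(k)\le 4k$. This would be sharp when $k\ge4$ is a power of two.

Vinogradov proved that $G(k)\ll k\log k$. After work of Vaughan [12] and Wooley [14], Brüdern and Wooley [3] reached $G(k)\le\lceil k(\log k+4.20032)\rceil$. In November 2026, Chow and Dietmann [6] proved that $G(k)\ll k$. Davidson then proved $G(k)<6.873k$ for all $k$ [7], and

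$$\limsup_{k\to\infty}G(k)/k\le 6.216216302$$

in [8]. The last bound is the best known to us for large $k$.

**Theorem 1.** *One has $\limsup_{k\to\infty}G(k)/k<4.995$. In particular $G(k)\le 5k$ for all large $k$, and $4k\le G(k)\le5k$ for all large powers of two.*

We do not reach the conjectured bound $4k$, and we have not computed how large $k$ must be.

Let $\mathcal A(P,R)$ be the set of positive integers up to $P$ with no prime factor exceeding $R$, and write $e(z)=e^{2\pi iz}$. Call $\Delta$ *admissible for $s$* if for every $\varepsilon>0$ there is $\eta>0$ such that

$$\int_0^1\Big|\sum_{x\in\mathcal A(P,P^\eta)}a_xe(\alpha x^k)\Big|^sd\alpha\ll P^{s-k+\Delta+\varepsilon}$$

uniformly for $|a_x|\le1$. Define a nondecreasing function $\psi:(0,1]\to(0,1]$ by

$$\psi(u)=\begin{cases}u(2-u),&1/2\le u\le1,\\ u(3-2u+u^2)/(1+u),&1/5\le u<1/2,\\ u(4+2u)/(1+5u),&1/35\le u<1/5,\end{cases}$$

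and, for $0<u<1/35$, by

$$\frac2{\psi(u)}=\min_{r\in\mathbb Z,\ r\ge4}\ \max\Big\{r(r+1),\ r+\frac2{(r+1)u}\Big\}.\tag{1.1}$$

Put $C=\int_0^12\,du/\psi(u)$. We show in §7 that $C\le4.9941$.

**Theorem 2.** *Fix $\delta\in(0,1)$ and $\varepsilon>0$, and let $k$ be sufficiently large.*

1. *The exponent $\delta k$ is admissible for $s\ge\big(\varepsilon+\int_\delta^12\,du/\psi(u)\big)k$.*
2. *The exponent $1/k$ is admissible for $s\ge(C+\varepsilon)k$.*

**Corollary 3.** *Let $k$ be sufficiently large. Then $\gg_k X^{0.775}$ integers up to $X$ are sums of $k$ positive $k$th powers. If $k$ is not a power of two, almost all positive integers are sums of $\lfloor5k/2\rfloor$ positive $k$th powers.*

For the first assertion, the exponents of [14] give $0.7215\ldots$ in the limit.

### The method

Our starting point is the paper [2] of Brüdern and Wooley on biquadrates. They apply Schwarz's inequality to reach a nonnegative mean value, discard the smoothness of the variables there, and then use classical Weyl sums. On a set of large values this is the Keil–Zhao device [2, §5], a form of the Halász–Montgomery method. Chow and Dietmann apply such an argument on the fibres of $\alpha\mapsto m^k\alpha$.

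The device loses a square root. We show that the loss disappears when the frequency $\alpha$ is a sum of independent pieces (Proposition 3.2). Averaging over these pieces also gives an extra saving in each differencing step.

A set of large values need not have this product structure. In §5 we use entropy to show that it nearly does at most stages of the removal of factors. This step is related to the pinning, or correlation rounding, lemma of [10, 11].

Throughout, $\tau$ is the divisor function, and multiplicative constants may depend on $k$, $s$ and $\varepsilon$.

## 2. Exponential sums to powerful moduli

Let $m$ be squarefree, with all prime factors greater than $k$. A *sum of type $v$*, where $1\le v\le k$, is a function

$$K(\theta)=Q^{-1}\sum_{x\equiv x_0\ (m)}W(x/Q)\,e(\theta F(x)).$$

Here $F\in\mathbb Z[x]$ satisfies $F\equiv a_0x^v\pmod m$ coefficientwise, and $(a_0x_0,m)=1$. The weight $W$ is real, smooth and supported in $[-2,2]$, with $W^{(j)}\ll_j1$.

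Write $F_j=F^{(j)}/j!\in\mathbb Z[x]$. If $0\le j<v$ and $x\equiv x'\equiv x_0\pmod m$, then

$$F_j(x)-F_j(x')=(x-x')\cdot(\text{an integer coprime to }m),\tag{2.1}$$

because $F_j'(x_0)$ is coprime to $m$.

The next lemma adapts Heath-Brown's derivative estimate [9] to these sums.

**Lemma 2.1.** *Let $K$ have type $v>r\ge1$. Let $\theta$ have reduced denominator $q$, where $q\mid m^k$ and $q\nmid m$.*

*(a) If $qm\le Q^{1-\varepsilon}$, then $K(\theta)\ll Q^{-1}$.*

*(b) If $0<\kappa\le\frac1{r(r+1)}$ and $q\le Q^{r+1-r(r+1)\kappa}$, then $K(\theta)\ll m^2Q^{\varepsilon-\kappa}$.*

*Proof.* (a) Some prime $p$ has $p^2\mid q$. Put $H=\operatorname{lcm}(q,m)/p$. Then $m\mid H$, the number $\theta H$ has denominator $p$, and $\theta H^2\in\mathbb Z$. For $x\equiv x_0\pmod m$ we have $p\nmid F'(x)$, so $\sum_{z\bmod p}e(\theta F(x+zH))=0$. Thus the unweighted summand has mean zero and period at most $qm$. Poisson summation gives (a).

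(b) We first prove that

$$K(\theta)\ll mQ^\varepsilon(q^{-1/2}+q^{1/2}Q^{-1}),\tag{2.2}$$

and that, for $r\ge2$ and $q\ge Q^{(r+1)/2}$,

$$K(\theta)\ll mQ^\varepsilon(Q^{-1}+qQ^{-r-1})^{1/(r(r+1))}.\tag{2.3}$$

For (2.2), take $r=1$ in what follows. Let $d$ be the least positive multiple of $m$ with $q\mid d^{r+1}$. Then $q^{1/(r+1)}\le d\le mq^{1/(r+1)}$. Both bounds are trivial if $d>Q$, so assume $Y=\lfloor Q/d\rfloor\ge1$.

Shift $x$ by $dy$, average over $1\le y\le Y$, and separate the variables in $W$ by Fourier inversion. This gives

$$K(\theta)\ll\sup_\omega Q^{-1}\sum_{\substack{|x|\le3Q\\x\equiv x_0\ (m)}}\big|S(\alpha_1(x)+\omega,\alpha_2(x),\dots,\alpha_r(x))\big|,$$

where

$$\alpha_j(x)=\theta d^jF_j(x),\qquad S(\boldsymbol\alpha)=Y^{-1}\sum_{y\le Y}e(\alpha_1y+\dots+\alpha_ry^r).$$

Let $q_1$ be the denominator of $\theta d^r$. Then $q_1\mid d$ and $q_1\ge q/d^r\ge d/m^{r+1}$. By (2.1), $\alpha_r(x)$ modulo $1$ determines $x$ modulo $q_1$.

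When $r=1$, summing the geometric series gives $K(\theta)\ll q_1^{-1}+Y^{-1}\log Q$. This proves (2.2).

Now let $r\ge2$ and $t=r(r+1)$. Divide $(\mathbb R/\mathbb Z)^r$ into boxes $\mathcal B$ with sides $Y^{-1},\dots,Y^{-r}$. Vinogradov's mean value theorem [1] states that

$$\int_{[0,1]^r}\Big|\sum_{y\le Y'}e(\alpha_1y+\dots+\alpha_ry^r)\Big|^td\boldsymbol\alpha\ll Y^{t/2+\varepsilon}\qquad(Y'\le Y).$$

Partial summation within each box therefore gives $\sum_{\mathcal B}\sup_{\mathcal B}|S|^t\ll Y^\varepsilon$. Let $n_{\mathcal B}$ count the $x$ whose coefficient vector lies in $\mathcal B$. Since $\sum n_{\mathcal B}\ll Q$, Hölder's inequality yields

$$K(\theta)\ll Q^\varepsilon\sup_\omega\Big(Q^{-2}\sum_{\mathcal B}n_{\mathcal B}^2\Big)^{1/t}.\tag{2.4}$$

The $x$ belonging to one box lie in at most

$$(d/q_1)(1+q_1Y^{-r})\ll m^{r+1}(1+qQ^{-r})$$

classes modulo $d$. By Cauchy's inequality, $\sum n_{\mathcal B}^2$ is at most this quantity times the number of pairs $x,x+dh$ in a common box. For such a pair $h\ll Y$, and

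$$\|rh\alpha_r(x)\|=\|\alpha_{r-1}(x+dh)-\alpha_{r-1}(x)\|\le Y^{1-r}.$$

Given $h\ne0$, this holds for $\ll Q(Y^{1-r}+(h,q_1)/q_1)$ values of $x$. Also $Y\le d$, since $q\ge Q^{(r+1)/2}$. The number of pairs is therefore

$$\ll Q\big(1+Y^{2-r}+\tau(q_1)Y/q_1\big)\ll m^{r+1}Q^{1+\varepsilon}.$$

Substitution in (2.4) proves (2.3).

We now deduce (b). For $q\le Q$, use (a) or (2.2). For $q\ge Q^{(r+1)/2}$, use (2.2) if $r=1$ and (2.3) otherwise. In the remaining case, $Q^{(j+1)/2}\le q<Q^{(j+2)/2}$ for some $1\le j<r$. If $j=1$, then (2.2) saves $Q^{1/4}$. If $j\ge2$, then (2.3) with $j$ in place of $r$ saves $Q^{1/(j(j+1))}$. Both savings exceed $Q^\kappa$. ∎

## 3. Mean squares over product measures

Fix $0<u<1$ and $0<\xi<1/20$. Let $k$ be large in terms of $u$, and let $m$ be as in §2, with $m\le Q^\xi$. In this section $X\preccurlyeq Y$ means $X\ll Q^{O(\xi)}Y$. **The constant in $O(\xi)$ is independent of $k$ and $\xi$.** The multiplicative constant may depend on $k,u,\xi$.

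Let $q_1,\dots,q_l$ be pairwise coprime divisors of $m^k$, each at most $Q^\xi$. Let $\nu_i$ be a nonnegative measure on $q_i^{-1}\mathbb Z/\mathbb Z$, with total mass at most $1$ and all atoms at most $q_i^{-u}$. We call $\nu=\nu_1*\dots*\nu_l$ a *spread measure* with *modulus* $q=q_1\cdots q_l$. A *factor* of $\nu$ is the convolution of some of the $\nu_i$.

By the Chinese remainder theorem, $\nu$ is a product measure with atoms at most $q^{-u}$. We use three further facts.

* If $q\ge Q^z$ with $z\ge0$, some factor has modulus in $(Q^{z-\xi},Q^z]$.
* The restriction of $\nu$ to the points of exact denominator $\tilde q$ is spread with modulus $\tilde q$.
* The image of $\nu$ under $\theta\mapsto h\theta$ is $(h,q)$ times a spread measure with modulus $q$.

We also need a differencing inequality. Let $\nu'$ be spread with modulus $q'$, and let $K$ have type $v\ge2$. Orthogonality and (2.1) give, for real $\theta$,

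$$\int|K(\theta'+\theta)|^2d\nu'(\theta')\le q'^{-u}\sum_{a\bmod q'}|K(a/q'+\theta)|^2=\frac{q'^{1-u}}Q\sum_{\substack{|h|\le4Q\\q'\mid h,\ m\mid h}}K_h(h\theta).\tag{3.1}$$

The term $h=0$ is $O(1)$. For $h\ne0$, the sum $K_h$ has polynomial $(F(x+h)-F(x))/h$ and weight $W(t)W(t+h/Q)$. This polynomial is congruent to $F'$ modulo $m$, so $K_h$ has type $v-1$.

For $u\ge1/35$, put

$$y=\begin{cases}1,&u\ge1/2,\\(2-u)/(1+u),&1/5\le u<1/2,\\3/(1+5u),&1/35\le u<1/5,\end{cases}\qquad\beta=uy.$$

Then $\beta<1$ and $\psi(u)=u(1-\beta)+\beta$.

**Lemma 3.1.** *Let $u\ge1/35$, let $K$ have type at least $3$, and let $\nu$ be spread with modulus $q\in(Q^{y-4\xi},Q^{y-3\xi}]$. Then $\int|K|\,d\nu\preccurlyeq Q^{-\beta}$.*

*Proof.* The points with denominator dividing $m$ contribute $\ll mq^{-u}\preccurlyeq Q^{-\beta}$. By Lemma 2.1(a), the other points with denominator at most $Q^{1-2\xi}$ contribute $O(Q^{-1})$. This settles the case $u\ge1/2$.

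If $1/5\le u<1/2$, put $\lambda=3u/(1+u)$ and $y'=1$. If $u<1/5$, put $\lambda=5u/(1+5u)$ and $y'=2-2\lambda$. In both cases $1/8\le\lambda<1$, and

$$y=1-\lambda+y',\qquad u(1-\lambda)+\lambda=2\beta.$$

Apply Lemma 2.1(a) in the first case, and Lemma 2.1(b) with $r=1$ in the second. This shows that a sum of type at least $2$ is $\preccurlyeq Q^{-\lambda}$ at every point of $m^{-k}\mathbb Z$ whose denominator is at most $Q^{y'-2\xi}$ and does not divide $m$.

Restrict $\nu$ to one exact denominator $\tilde q>Q^{1-2\xi}$. Write the restriction as $\nu'*\nu''$, with moduli $q'\in(Q^{1-\lambda-\xi},Q^{1-\lambda}]$ and $q''$. Then

$$Q^{\lambda-2\xi}\le q''\le Q^{y'-2\xi},$$

and each $\theta$ in the support of $\nu''$ has exact denominator $q''$.

In (3.1), the denominator of $h\theta$ divides $m$ only if $q''\mid hm$. This happens for $\ll Qm/(q'q'')$ nonzero $h$. Hence

$$\int|K|^2\,d(\nu'*\nu'')\preccurlyeq q'^{-u}\Big(\frac{q'}Q+\frac1{q''}+Q^{-\lambda}\Big)\preccurlyeq Q^{-2\beta}.$$

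Apply Cauchy's inequality and sum over the $\tau(q)\preccurlyeq1$ choices of $\tilde q$. ∎

**Proposition 3.2.** *There is $A=A(u)$ with the following property. If $\mu$ is spread with modulus at least $Q^A$, and $|b_w|\le1$, then*

$$\int\Big|Q^{-1}\sum_{\substack{w\le Q\\(w,m)=1}}b_we(\theta w^k)\Big|^2d\mu(\theta)\preccurlyeq Q^{-\psi(u)}.$$

*Proof.* We first show that, for a suitable $A_0=A_0(u)$, every spread measure with modulus at least $Q^{A_0}$ has a factor $\nu$ such that

$$\int|K|^2d\nu\preccurlyeq Q^{-\psi(u)}\quad\text{for all }K\text{ of type }k.\tag{3.2}$$

Suppose $u\ge1/35$. Take disjoint factors $\nu',\nu''$ with moduli $q'\in(Q^{1-\beta-\xi},Q^{1-\beta}]$ and $q''\in(Q^{y-4\xi},Q^{y-3\xi}]$. For $h\ne0$, Lemma 3.1 gives

$$\int|K_h(h\theta)|\,d\nu''(\theta)\preccurlyeq(h,q'')Q^{-\beta}.$$

The sum of $(h,q'')$ over the nonzero $h$ in (3.1) is $\ll\tau(q'')Q/q'$. So for $\nu=\nu'*\nu''$,

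$$\int|K|^2d\nu\preccurlyeq q'^{-u}(q'/Q+Q^{-\beta})\preccurlyeq Q^{-\psi(u)}.$$

Suppose instead $u<1/35$. Let $r$ attain the minimum in (1.1), and put $\kappa=\psi(u)/2$ and $z=r+1-r(r+1)\kappa$. Then $r(r+1)\kappa\le1$ and $uz\ge2\kappa$. Take a factor $\nu$ with modulus $q\in(Q^{z-\xi},Q^z]$. Lemma 2.1(b) bounds the integral by $\preccurlyeq mq^{-u}+Q^{-2\kappa}$. This proves (3.2).

Now take $A=2A_0+2$. Write $\hat\mu(n)=\int e(n\theta)\,d\mu(\theta)$, and let $\check\mu$ be the reflection of $\mu$. If $\mu_0$ is spread, so is $\mu_0*\check\mu_0$, with the same component moduli. Hence $\mu$ has two disjoint factors $\mu',\mu''$ such that both $\mu'*\check\mu'$ and $\mu''*\check\mu''$ satisfy (3.2). Moreover,

$$|\hat\mu|\le|\hat\mu'||\hat\mu''|\le\tfrac12\big(|\hat\mu'|^2+|\hat\mu''|^2\big).\tag{3.3}$$

At the cost of a factor $m^2$, restrict $w$ to one reduced class $x_0$ modulo $m$. Expand the square and apply (3.3). All terms are now nonnegative, so we may replace $|b_w|$ by $W(w/Q)$, where $W\ge0$ and $W\ge1$ on $[0,1]$. The contribution of $\mu'$ is at most

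$$Q^{-2}\sum_{w\equiv w'\equiv x_0\ (m)}W(w/Q)W(w'/Q)\,|\hat\mu'(w^k-w'^k)|^2=\int|K|^2\,d(\mu'*\check\mu'),$$

where $K$ has polynomial $x^k$. The same holds for $\mu''$, and (3.2) completes the proof. ∎

## 4. Reduction to large values

Let $\mathcal S(P,R)$ be the set of squarefree integers up to $P$ whose prime factors lie in $(k,R]$. Consider the sums

$$f(\alpha)=\sum_{x\in\mathcal S(P,R)}a_xe(\alpha x^k),\qquad|a_x|\le1.$$

Let $U_s(P,R)$ be the supremum of $\int_0^1|f|^s$ over the coefficients. For $s\ge2$ define

$$\Delta(s)=k-s+\lim_{\eta\to0}\limsup_{P\to\infty}\frac{\log U_s(P,P^\eta)}{\log P}.$$

From now on $R=P^\eta$. The symbol $o(1)$ refers to letting $P\to\infty$ and then $\eta\to0$, with all other parameters fixed. We write $X\lesssim Y$ for $X\le P^{o(1)}Y$.

Since $U_s\le U_{s+t}\le P^tU_s$, the function $\Delta$ is continuous and nonincreasing. Also $|\mathcal S(P,R)|=P^{1-o(1)}$, so Hölder's inequality and the trivial bound give $k-s/2\le\Delta(s)\le k$. Estimating trivially when $Y$ is below a small power of $P$, we obtain

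$$U_s(Y,R)\lesssim Y^{s-k+\Delta(s)}\qquad(1\le Y\le P).\tag{4.1}$$

**Lemma 4.1.** *The exponent $\Delta(s)$ is admissible for $s$.*

*Proof.* Write $x\in\mathcal A(P,R)$ as $zw$, where $z$ is the product of the prime powers $p^j\,\|\,x$ with $p\le k$ or $j\ge2$. Then $w\in\mathcal S(P/z,R)$. Apply Minkowski's inequality in $z$, followed by (4.1). The result follows because $(s-k+\Delta(s))/s\ge1/2$, while the sum of $z^{-1/2}$ over these $z\le P$ is $O(\log P)$. ∎

Say that $\rho\in(0,1/2)$ is a *slope at $s$* if there is $c>0$ such that, uniformly in $f$,

$$\int_{|f|\ge P^{1-\rho}}|f|^s\,d\alpha\lesssim P^{s-k+\Delta(s)-c}.$$

**Lemma 4.2.** *Suppose that $a<b$, that $\Delta(s_0)\le b$, and that $\rho$ is a slope at every $s\ge s_0$ with $\Delta(s)>a$. Then $\Delta(s_0+(b-a)/\rho)\le a$.*

*Proof.* If $\rho$ is a slope at $s$, splitting the integral at $|f|=P^{1-\rho}$ gives $\Delta(s+t)\le\Delta(s)-\min(c,\rho t)$. Consider the set of $s\ge s_0$ with $\Delta(s)\le\max\{a,b-\rho(s-s_0)\}$. It is closed, contains $s_0$, and contains a right neighbourhood of each of its points. It is therefore $[s_0,\infty)$. ∎

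We now factor the variables, following Vaughan [12]. Fix an integer $N\ge1$. Let $B$ be a fixed positive power of $P$ such that $M=B^N\le P^{1/4}$.

Given $x\in\mathcal S(P,R)$ with $x>M$, list its prime factors in decreasing order. Group them greedily into blocks $m_1,\dots,m_N\in(B/R,B]$, leaving a cofactor $w$. Let $\pi_i$ be the least prime factor of $m_i$, and put $\pi_0=R+1$.

For each of the at most $R^N$ vectors $\boldsymbol\pi$, the corresponding part of $f$ has the form

$$\sum_{m\in\mathcal M}f_m(m^k\alpha),\qquad f_m(\theta)=\sum_wb_{m,w}e(\theta w^k),\qquad|b_{m,w}|\le1.$$

Here $m=m_1\cdots m_N\in(M/R^N,M]$, and the prime factors of $m_i$ lie in $[\pi_i,\pi_{i-1})$. Each $w$ lies in $\mathcal S(P/m,R)$ and has all its prime factors below $\pi_N$. Consequently:

* $m$ determines its blocks;
* for any $m,m'\in\mathcal M$, the blocks $m_i$ and $m'_j$ are coprime when $i\ne j$;
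* every $w$ is coprime to every element of $\mathcal M$.

For $V,L\ge1$ put

$$\mathcal G(\alpha)=\{m\in\mathcal M:|f_m(m^k\alpha)|\ge V\},\qquad E=\{\alpha\in\mathbb R/\mathbb Z:|\mathcal G(\alpha)|\ge L\}.$$

By (4.1),

$$\operatorname{meas}\{\theta:|f_m(\theta)|\ge V\}\lesssim\sigma:=V^{-s}(P/M)^{s-k+\Delta(s)}.\tag{4.2}$$

**Lemma 4.3.** *Let $0<\rho<1/2$, $a<\Delta(s)$ and $b\le s$. Suppose that*

$$\operatorname{meas}E\lesssim\sigma M^{a-k}(M/L)^b\tag{4.3}$$

*uniformly in $f$, $\boldsymbol\pi$, integers $1\le L\le M$, and $V\gtrsim P^{1-\rho}/M$. Then $\rho$ is a slope at $s$.*

*Proof.* Suppose $|f(\alpha)|\ge P^{1-\rho}$. The terms with $x\le M$, and those with $|f_m(m^k\alpha)|<1$, are negligible. By pigeonholing, there are $\boldsymbol\pi$ and powers of two $V,L$ with $\alpha\in E$ and $|f(\alpha)|\lesssim LV$. In particular $L\le M$ and $V\gtrsim P^{1-\rho}/M$. There are $P^{o(1)}$ choices of $(\boldsymbol\pi,V,L)$, and each contributes

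$$\lesssim(LV)^s\operatorname{meas}E\lesssim P^{s-k+\Delta(s)}M^{a-\Delta(s)}.\qquad∎$$

## 5. Product structure from entropy

**Proposition 5.1.** *Fix $0<u<\delta<1$ and $0<\rho<\psi(u)/2$. For all sufficiently large $k$, the number $\rho$ is a slope at every $s\ge(1-u)k$ with $\Delta(s)\ge\delta k$.*

*Proof.* Put $c=(\psi(u)-2\rho)/2$, and take $A$ from Proposition 3.2. Choose $\xi$ sufficiently small in terms of $u$ and $c$. Then choose integers $n$ and $N>n$, in that order, so that

$$\frac A{n\xi}+\frac nN+\frac{n^2\xi}{cN}<\frac{\delta-u}2.\tag{5.1}$$

Let $k\ge N$ be large. Use the factorisation of §4 with $B=P^{\xi/k}$. Then $m_i^k\le P^\xi$ and $M\le P^\xi$. We verify (4.3), and may assume that $\operatorname{meas}E>0$.

**Step 1: the random variables.** Let $T$ be a large common multiple of the numbers $m^k$ with $m\in\mathcal M$, and put $\Gamma=T^{-1}\mathbb Z/\mathbb Z$. All the level sets involved are finite unions of intervals. So for large $T$ we have

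$$|E\cap\Gamma|\ge\tfrac12T\operatorname{meas}E,\qquad\#\{\alpha\in\Gamma:m\in\mathcal G(\alpha)\}\lesssim T\sigma\quad(m\in\mathcal M).$$

Choose $\alpha$ uniformly from $E\cap\Gamma$, and then $m$ uniformly from $\mathcal G(\alpha)$. For $D\subseteq\{1,\dots,N\}$ put

$$m_D=\prod_{i\in D}m_i,\qquad Z_D=(m,\ m_D^k\alpha).$$

Let $H$ denote Shannon entropy, and let $h_j$ be the average of $H(Z_D)$ over $|D|=j$. Multiplication by $m^k$ is $m^k$-to-one on $\Gamma$, so

$$h_0\ge\log(\tfrac12T\operatorname{meas}E),\qquad h_N\le\log(T\sigma M^{1-k})+o(\log P).\tag{5.2}$$

It remains to bound $h_0-h_N$.

Fix disjoint sets $D,I$ with $|I|=n$, and write $Z=Z_{D\cup I}$. For each value of $Z$, choose $\theta_0\in\mathbb R/\mathbb Z$ with $m_I^k\theta_0=m_{D\cup I}^k\alpha$. There is a unique expression

$$m_D^k\alpha=\theta_0+\sum_{i\in I}X_i,\qquad X_i\in m_i^{-k}\mathbb Z/\mathbb Z.$$

Given $Z$, knowing $X_I=(X_i)_{i\in I}$ is equivalent to knowing $Z_D$. Likewise, knowing $X_i$ is equivalent to knowing $Z_{(D\cup I)\setminus\{i\}}$. Thus

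$$H(X_I\mid Z)=H(Z_D)-H(Z),\qquad H(X_i\mid Z)=H(Z_{(D\cup I)\setminus\{i\}})-H(Z).\tag{5.3}$$

Let $p$ and $p_i$ be the conditional probabilities, given $Z$, of the realised values of $X_I$ and $X_i$. The random variable $\Lambda=\log(p/\prod_ip_i)$ has mean

$$\mathcal T(D,I)=\sum_{i\in I}H(X_i\mid Z)-H(X_I\mid Z)\ge0.$$

Since $\mathbb Ee^{-\Lambda}\le1$, the negative part of $\Lambda$ has mean at most $1$. Markov's inequality gives

$$\mathbb P(\Lambda>c\log P)\le\frac{\mathcal T(D,I)+1}{c\log P}.\tag{5.4}$$

**Step 2: few coordinates are spread out.** Let $m'$ be a conditionally independent copy of $m$ given $(\alpha,m_D)$. Then $m'\in\mathcal G(\alpha)$ and $m'_D=m_D$. For $i\in I$ put

$$g_i=(m_i,m_i'),\qquad q_i=(m_i/g_i)^k.$$

Let $J$ be the random set of $i\in I$ with $p_i\le g_i^{-k}q_i^{-u}$. We claim that

$$\mathbb P\Big(\prod_{i\in J}q_i\ge P^A\ \text{ and }\ \Lambda\le c\log P\Big)=o(1).\tag{5.5}$$

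Condition on $Z$, which fixes $m$ and $\theta_0$. Take a union bound over the at most $2^nM$ values of $(m',J)$, and fix one with $m'_D=m_D$ and $\prod_{i\in J}q_i\ge P^A$. Write $p_i(\cdot)$ for the law of $X_i$ given $Z$. Because $\Lambda\le c\log P$, the probability to be estimated is at most

$$P^c\sum_{(x_i)}\prod_{i\in I}p_i(x_i).\tag{5.6}$$

Here the sum is over the tuples with $p_i(x_i)\le g_i^{-k}q_i^{-u}$ for all $i\in J$, and with

$$\Big|f_{m'}\Big((m'/m_D)^k\big(\theta_0+\textstyle\sum_{i\in I}x_i\big)\Big)\Big|\ge V.$$

For $i\in J$, restrict $p_i(\cdot)$ to its atoms of size at most $g_i^{-k}q_i^{-u}$. Let $\mu_i$ be the image of this restriction under multiplication by $(m'/m_D)^k$. Since $(m'/m_D,m_i)=g_i$, this map is $g_i^k$-to-one from $m_i^{-k}\mathbb Z/\mathbb Z$ onto $q_i^{-1}\mathbb Z/\mathbb Z$. So $\mu_i$ has atoms at most $q_i^{-u}$. The convolution of the $\mu_i$ is therefore spread, with modulus at least $P^A$.

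Fix the $x_i$ with $i\notin J$, and absorb them and $\theta_0$ into the coefficients of $f_{m'}$. The variables $w$ in $f_{m'}$ are coprime to $m$. Proposition 3.2 with $Q=P$, together with Chebyshev's inequality, bounds (5.6) by

$$\ll P^c(P/V)^2P^{-\psi(u)+O(\xi)}\lesssim P^{-c+O(\xi)}.$$

As $M\le P^\xi$, our choice of $\xi$ proves (5.5).

**Step 3: the entropy of the coordinates.** For $i\notin J$ we have $-\log p_i\le k\log g_i+u\log q_i$. For every $i$ we have

$$-\log p_i\le k\log g_i+\log q_i+(p_im_i^k)^{-1},$$

and the last term has mean at most $1$. Also

$$k\log g_i+u\log q_i\le u\xi\log P+(1-u)k\log g_i.$$

By (5.4) and (5.5),

$$\mathbb E\log\prod_{i\in J}q_i\le A\log P+\frac{n\xi}c\,\mathcal T(D,I)+o(\log P).$$

Combining these estimates gives

$$\frac1n\sum_{i\in I}H(X_i\mid Z)\le\Big(u\xi+\frac An+o(1)\Big)\log P+\frac\xi c\,\mathcal T(D,I)+\frac{(1-u)k}n\sum_{i\in I}\mathbb E\log g_i.\tag{5.7}$$

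Given $m'$, there are at most $\tau(m'_i)=P^{o(1)}$ choices for $g_i$. Given $g_i$, there are at most $B/g_i$ choices for $m_i$. By conditional independence,

$$H(m_i\mid\alpha,m_D)=H(m_i\mid\alpha,m_D,m')\le\log B-\mathbb E\log g_i+o(\log P).\tag{5.8}$$

**Step 4: averaging.** Put $d_j=h_{j-1}-h_j$, so that $0\le d_j\le\xi\log P$. Let $t_j$ be the average of $H(m_i\mid\alpha,m_D)$ over $|D|=j$ and $i\notin D$. Then $t_j\le\log B$. The chain rule, averaged over all orderings of the blocks, gives

$$t_0+\dots+t_{N-1}=H(m\mid\alpha)\ge\log L.$$

Hence

$$\sum_{j=n}^N(\log B-t_{j-n})\le\log(M/L).\tag{5.9}$$

For $n\le j\le N$, let $\mathcal T_j$ be the average of $\mathcal T(D,I)$ over disjoint $D,I$ with $|D|=j-n$ and $|I|=n$. By (5.3), $\mathcal T_j=\sum_{l=0}^{n-1}(d_j-d_{j-l})$. Telescoping gives

$$\sum_{j=n}^N\mathcal T_j\le n^2\xi\log P.\tag{5.10}$$

Averaging (5.7) and (5.8) over the same pairs $D,I$ yields

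$$d_j\le\Big(u\xi+\frac An+o(1)\Big)\log P+\frac\xi c\,\mathcal T_j+(1-u)k(\log B-t_{j-n}).$$

Sum over $n\le j\le N$, and use the trivial bound for $j<n$. Since $k\log M=N\xi\log P$, we obtain from (5.1), (5.9) and (5.10) that

$$h_0-h_N\le\tfrac12(u+\delta)k\log M+(1-u)k\log(M/L)+o(\log P).$$

With (5.2), this proves (4.3) for $a=1+(u+\delta)k/2$ and $b=(1-u)k$. For large $k$ we have $a<\delta k\le\Delta(s)$, and Lemma 4.3 applies. ∎

## 6. Small exponents

Proposition 5.1 is not uniform as $\delta\to0$. In that range the Gram matrix argument of Chow and Dietmann [6] suffices; see also the moment recursion in [7]. We prove the version needed for our sums.

**Proposition 6.1.** *Let $r\ge2$ be an integer with $12r^3<k$, and let $s\ge k+2$. Then $\rho$ is a slope at $s$ whenever*

$$0<\rho<\min\Big\{\frac1{4r^2},\ \frac{r\Delta(s)}{4k}\Big\}.$$

*Proof.* Use §4 with $N=1$ and $M=P^{r/(2k)}$, and put $Q=PR/M$. Fix $m\in\mathcal M$, so that $m^k\le Q^r$. With $W\ge0$ and $W\ge1$ on $[0,1]$, let

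$$K^*(\theta)=Q^{-1}\sum_{(x,m)=1}W(x/Q)e(\theta x^k).$$

If $\theta\in m^{-k}\mathbb Z\setminus m^{-1}\mathbb Z$, then Lemma 2.1(b) and the condition $12r^3<k$ give

$$K^*(\theta)\ll m^3Q^{\varepsilon-1/(r(r+1))}\ll P^{-1/(2r^2)}.$$

Fix $m'\in\mathcal M$ and a real number $\theta_0$. Suppose that $|f_{m'}(\theta_0+\theta)|\ge V$ at exactly $J$ points $\theta\in m^{-k}\mathbb Z/\mathbb Z$. For suitable unimodular $c_\theta$, Cauchy's inequality gives

$$(JV/Q)^2\le\sum_{\theta,\theta'}c_\theta\overline{c_{\theta'}}K^*(\theta-\theta').$$

The map $x\mapsto x^k$ is at most $P^{o(1)}$-to-one on the units modulo $m$. By Parseval's identity modulo $m$, the pairs in a common coset of $m^{-1}\mathbb Z$ therefore contribute $\lesssim J$. The other pairs contribute $\ll J^2P^{-1/(2r^2)}$. As $V/Q\gtrsim P^{-\rho}$, it follows that $J\lesssim P^{2\rho}$.

Each coset of $m^{-k}\mathbb Z/\mathbb Z$ thus contains $\lesssim(m,m')^kP^{2\rho}$ points $\alpha$ with $m'\in\mathcal G(\alpha)$. By (4.2),

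$$\operatorname{meas}\{\alpha:m,m'\in\mathcal G(\alpha)\}\lesssim\sigma M^{-k}(m,m')^kP^{2\rho}.\tag{6.1}$$

Put $G_0=2(M/L)\max_{m\le M}\tau(m)$. For each $m$, at most $L/2$ integers $m'\le M$ have $(m,m')>G_0$. So for $\alpha\in E$, the set $\mathcal G(\alpha)$ contains at least $L^2/2$ ordered pairs with $(m,m')\le G_0$. Summing (6.1) over all such pairs in $\mathcal M^2$ gives

$$\operatorname{meas}E\lesssim\sigma M^{-k}P^{2\rho}(M/L)^{k+2}.$$

This is (4.3) with $a=4\rho k/r<\Delta(s)$ and $b=k+2$. ∎

## 7. Proof of Theorem 2

Take a large integer $l$, and put $\gamma=(1-\delta)/l$. For $1\le i\le l$ define

$$\delta_i=1-i\gamma,\qquad u_i=\delta_i-\gamma,\qquad\rho_i=\tfrac12(1-\gamma)\psi(u_i).$$

Let $s_0=2\gamma k$ and $s_i=s_{i-1}+\gamma k/\rho_i$. Then $\Delta(s_0)\le k$ and $s_{i-1}\ge(i+1)\gamma k=(1-u_i)k$.

For large $k$, Proposition 5.1 and Lemma 4.2 give $\Delta(s_i)\le\delta_ik$ by induction on $i$. As $l\to\infty$, the ratio $s_l/k$ tends to $\int_\delta^12\,du/\psi(u)$. With Lemma 4.1, this proves part 1.

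For part 2, suppose that $s\ge k+2$ and $\Delta(s)\le\delta k$, where $\delta\le1/8$. Put

$$r=\lfloor\min(\delta^{-1/3},k^{1/4})\rfloor,\qquad\rho=r\delta/8.$$

For large $k$, Proposition 6.1 and Lemma 4.2 give $\Delta(s+4k/r)\le\delta k/2$.

Start from part 1 with a small fixed $\delta_0$, and halve $\delta$ until it is at most $k^{-2}$. The total increase in $s$ is at most an absolute constant times

$$k(\delta_0^{1/3}+k^{-1/4}\log k).$$

This is less than $\varepsilon k/2$ when $\delta_0$ is small and $k$ is large. ∎

**The value of $C$.** Direct integration gives the following contributions.

| Range of $u$ | $\int2\,du/\psi(u)$ | Upper bound |
|---|---|---|
| $[1/2,1]$ | $\log3$ | $1.0987$ |
| $[1/5,1/2]$ | $\frac23\log\frac52+\frac13\log\frac{88}{75}+\frac{4\sqrt2}3\arctan\frac{\sqrt2}8$ | $0.9941$ |
| $[1/35,1/5]$ | $\frac12\log7+\frac92\log\frac{77}{71}$ | $1.3381$ |
| $[1/40,1/35]$ | $\frac1{14}$ | $0.0715$ |

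For $r\ge4$ put $v_r=2/(r^2(r+1))$, so that $v_4=1/40$. On $[v_{r+1},v_r]$, equation (1.1) gives

$$\frac2{\psi(u)}\le\min\Big\{(r+1)(r+2),\ r+\frac2{(r+1)u}\Big\}.$$

The integral of the right side over this interval is

$$I_r=\frac2{r(r+1)}+\frac2{r+1}\log\Big(1+\frac2r+\frac2{r^2}\Big)\le\frac6{r(r+1)}.$$

We have $I_4<0.2943$, $I_5<0.1974$ and $\sum_{r\ge6}I_r\le1$. Adding all the contributions gives $C\le4.9941$.

## 8. Waring's problem

Let $k$ be large and let $\eta>0$ be small and fixed. Now put $f(\alpha)=\sum_{x\in\mathcal A(P,P^\eta)}e(\alpha x^k)$. Let $\mathfrak M(Z)$ be the set of $\alpha\in\mathbb R/\mathbb Z$ with $\|q\alpha\|\le ZP^{-k}$ for some $1\le q\le Z$, and let $\mathfrak m$ be the complement of $\mathfrak M(P)$.

We use three known estimates, which are collected in this form in [6].

**(A)** By [4, Theorem 1.1], $\sup_{\mathfrak m}|f|\ll P^{1-\rho_k}$, where $\rho_k^{-1}=k(\log k+8.02113)$.

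**(B)** By [5, Theorem 1.3], there is $\omega_k>0$ such that, for $1\le Z\le P$,
$$\int_{\mathfrak M(P)\setminus\mathfrak M(Z)}|f|^{2k}\,d\alpha\ll P^kZ^{-\omega_k}.$$

**(C)** There is $c_\eta>0$ such that, for bounded $q$ and $z$ with $(a,q)=1$ (see [12, §5]),
$$f(a/q+zP^{-k})=c_\eta P\,q^{-1}\sum_{x=1}^qe(ax^k/q)\int_0^1e(zt^k)\,dt+o(P).$$

Let $s\ge2k$ be an integer. Apply (C) on $\mathfrak M(Z)$ and (B) on the rest of $\mathfrak M(P)$. Letting $P\to\infty$ and then $Z\to\infty$ gives, uniformly for $P^k/2\le n\le P^k$,

$$\int_{\mathfrak M(P)}f(\alpha)^se(-n\alpha)\,d\alpha=\Big(c_\eta^s\frac{\Gamma(1+1/k)^s}{\Gamma(s/k)}\mathfrak S_s(n)+o(1)\Big)n^{s/k-1}.\tag{8.1}$$

Here $\mathfrak S_s(n)$ is the classical singular series. It satisfies $\mathfrak S_s(n)\gg1$ for $s\ge4k$. If $k$ is not a power of two, this holds already for $s\ge3k/2$ [13, Chapter 4].

Fix $\varepsilon>0$. For large $k$ we have $\varepsilon k\rho_k>3/k$. Theorem 2(2) and (A) therefore give

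$$\int_{\mathfrak m}|f|^s\,d\alpha\ll P^{s-k-1/k}\qquad\text{for }s\ge(C+2\varepsilon)k.\tag{8.2}$$

*Proof of Theorem 1.* Take $P=n^{1/k}$. By (8.1) and (8.2), every large $n$ is a sum of $s$ positive $k$th powers whenever $s\ge\max\{4,C+2\varepsilon\}k$. Since $C\le4.9941$ and $\varepsilon$ is arbitrary, the theorem follows. ∎

*Proof of Corollary 3.* We have $\psi(0.224)<1/2$, so

$$\int_{0.224}^1\frac{2\,du}{\psi(u)}<1.0987+0.9941-4(0.024)<2.$$

By Theorem 2(1), the exponent $0.224k$ is admissible for $2k$. Cauchy's inequality shows that the sums of $k$ $k$th powers of elements of $\mathcal A(P,P^\eta)$ take at least

$$|\mathcal A(P,P^\eta)|^{2k}\Big/\int_0^1|f|^{2k}\,d\alpha\gg P^{0.775k}$$

distinct values. Taking $X=kP^k$ proves the first assertion.

For the second, put $t=\lfloor5k/2\rfloor$. Bessel's inequality and (8.2) give

$$\sum_n\Big|\int_{\mathfrak m}f(\alpha)^te(-n\alpha)\,d\alpha\Big|^2\ll P^{2t-k-1/k}.$$

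By (8.1), the major arcs contribute $\gg P^{t-k}$ for each $n\in[P^k/2,P^k]$. Hence all but $O(P^{k-1/k})$ of these $n$ are sums of $t$ positive $k$th powers. Summing over dyadic ranges completes the proof. ∎
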